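\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Bl}{Bl}
\DeclareMathOperator{\tr}{tr}
\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\LL}{\mathbb L}
\newcommand{\PP}{\mathbb P}
\newcommand{\Aff}{\mathbb A}
\newcommand{\DM}{\mathrm{DM}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
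\newcommand{\cG}{\mathcal G}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}

\begin{document}

\title[Motivic zeta functions of conic bundles]{A rationality criterion for motivic zeta functions of conic bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By a theorem of Larsen and Lunts, the Kapranov motivic zeta function of a complex surface is rational exactly when the surface is birationally ruled. We prove the corresponding criterion for all threefolds birational to conic bundles, except those birational to smooth cubics: the zeta function is rational if and only if the threefold is birational to the product of a curve and a plane. When it is not rational, it satisfies no algebraic differential equation, even after the Lefschetz class $\LL$ is set equal to $1$. In particular, there are stably rational threefolds with irrational zeta function. The proof uses a motivic measure that records the dimensions of the local factors of orbifold quantum cohomology.
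\end{abstract}

\maketitle

\section{Introduction}

We work over $\CC$. Let $K_0(\cV)$ be the Grothendieck ring of varieties and let $\LL=[\Aff^1]$. A \emph{motivic measure} is a ring homomorphism with source $K_0(\cV)$. The \emph{Kapranov zeta function} of a quasi-projective variety $X$ is
\[
Z(X,t)=\sum_{n\ge0}[\Sym^nX]\,t^n\in K_0(\cV)[[t]],\qquad \Sym^nX=X^n/S_n,
\]
and $Z_\mu(X,t)$ denotes its image under a measure $\mu$. A power series is \emph{rational} if it is a quotient of two polynomials, with a denominator of constant term $1$. As in \cite{LL2}, we call $Z(X,t)$ \emph{pointwise rational} if $Z_\mu(X,t)$ is rational for every measure $\mu$ with values in a field.

Kapranov \cite{Ka} proved that the zeta function of a curve is rational and asked what happens for other varieties. Larsen and Lunts found the first irrational examples \cite{LL1} and then settled the case of surfaces.

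\begin{theorem}[{\cite[Theorem 1.1]{LL2}}]\label{thm:LL}
The zeta function of a smooth connected projective surface is rational if and only if the surface is birational to $C\times\PP^1$ for some curve $C$.
\end{theorem}

Shein \cite{Sh} extended the irrationality statement to every dimension greater than one, for varieties that have nonnegative Kodaira dimension or a nonzero holomorphic form of positive even degree. Fano examples appear in \cite{HB}. These arguments pass through $K_0(\cV)/(\LL)$, which sees only stable birational types. Using Galois representations, Larsen and Lunts \cite{LL3} found a K3 surface over $\QQ$ whose zeta function stays irrational when $\LL$ is inverted. Shein raises the question of when rationality holds over $K_0(\cV)[1/\LL]$, and remarks that a criterion like Theorem \ref{thm:LL} seems out of reach in higher dimension.

For threefolds, the results of \cite{Sh} leave open the rationally connected varieties and the fibrations in rational surfaces over curves. We give a criterion for those that are birational to conic bundles. Recall that a \emph{standard conic bundle} is a flat morphism $X\to S$ from a smooth projective threefold to a smooth projective surface, whose fibers are conics, and such that the preimage of every irreducible curve is irreducible. Its discriminant $\Delta\subset S$ is a nodal curve, possibly empty. Every conic bundle over a surface is birational to a standard one \cite{Sa}.

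\begin{theorem}\label{thm:criterion}
Let $X$ be a smooth projective threefold birational to a standard conic bundle with base $S$ and discriminant $\Delta$. Assume that $X$ is not birational to a smooth cubic threefold. The following are equivalent:
\begin{itemize}
\item[(a)] $Z(X,t)$ is rational over $K_0(\cV)$;
\item[(b)] $Z(X,t)$ is rational over $K_0(\cV)[1/\LL]$;
\item[(c)] $Z(X,t)$ is pointwise rational;
\item[(d)] $2K_S+\Delta$ is not pseudo-effective;
\item[(e)] $X$ is birational to $C\times\PP^2$ for some curve $C$.
\end{itemize}
\end{theorem}

Thus a rationally connected $X$ as in the theorem has a rational zeta function if and only if it is a rational variety. No genericity assumption is made.

The equivalence of (d) and (e) is a form of Shokurov's conjecture on conic bundles. For rational $S$, that conjecture was recently proved by Cavenaghi, Katzarkov, Pomerleano and Zhang \cite{CKPZ}, using the theory of atoms of Katzarkov, Kontsevich, Pantev and Yu \cite{KKPY}. We do not use their result. The new content of Theorem \ref{thm:criterion} is that each of (a), (b), (c) implies (d). This requires control of all the symmetric powers of $X$, and it follows from a stronger statement.

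\begin{theorem}\label{thm:main}
Let $R=\QQ[x_2,x_3,x_5,\dots]$ be the polynomial ring with one variable for each prime. There is a motivic measure $\nu\colon K_0(\cV)\to R$ with $\nu(\LL)=1$ and the following property. If a smooth projective threefold $X$ is birational to a standard conic bundle with $2K_S+\Delta$ pseudo-effective, then $Z_\nu(X,t)$ satisfies no nontrivial algebraic differential equation over $\Frac(R)(t)$.
\end{theorem}

Theorem \ref{thm:main} applies to stably rational threefolds constructed in \cite{BCSS}. Their zeta functions are rational modulo $\LL$ and also in rational Chow motives (Proposition \ref{prop:stable}), so neither of these realizations could prove Theorem \ref{thm:criterion}.

Let us describe the proof. The measure $\nu$ lists the dimensions of the local factors of big quantum cohomology at a generic point, each dimension being factored into primes. It is a numerical version of the atomic decomposition of \cite{KKPY}. If $Z(X,t)$ is rational, then only finitely many primes occur in $Z_\nu(X,t)$. We cannot compute the quantum cohomology of a resolution of $\Sym^nX$, so we replace it by a stack. In Section \ref{sec:measure} we define $\nu$ for Deligne--Mumford stacks. The main point is a linear relation among the fixed components of a torus action (Proposition \ref{prop:torus}). It contains a numerical form of Iritani's blow-up theorem \cite{Ir2}, and we prove it by taking determinants of the Seidel operator. In Section \ref{sec:sym} we show that $\Sym^nX$ may be replaced by the stack $[X^n/S_n]$.

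In Section \ref{sec:main} we replace $X$ itself by a two-dimensional gerbe $\cG$ with canonical class $K_S+\Delta/2$. When this class is nef, a degree argument exhibits a local factor for $[\cG^n/S_n]$ whose dimension is a generalized partition number. These numbers have infinitely many prime divisors. Section \ref{sec:applications} contains applications.

We do not obtain a criterion for all threefolds. For a cubic threefold the class $K_S+\Delta/2$ is anti-ample, and the degree argument fails. Fano threefolds and del Pezzo fibrations of degree at most three are covered only when they are birational to conic bundles.

\section{A motivic measure on stacks}\label{sec:measure}

By a \emph{stack} we mean a Deligne--Mumford stack of finite type. It is \emph{smooth projective} if it is smooth and proper and has a projective coarse space. Such stacks are global quotients \cite[Theorem 4.4]{Kr}. We use genus zero orbifold Gromov--Witten theory as in \cite{AGV,Ts}.

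\subsection{Local factors of quantum cohomology}

For a smooth projective stack $\cX$, let $H(\cX)=H^*(I\cX,\CC)$ be the cohomology of its inertia stack. A class in $H^i$ of a component of age $a$ has \emph{parity} $i$ and \emph{degree} $i/2+a$. Choose a basis $\phi_a$ of the even part $H^{\ev}(\cX)$. The quantum product $\star$ at $\tau=\sum\tau_a\phi_a$ makes $H(\cX)\otimes\CC[[Q,\tau]]$ a supercommutative algebra, where the Novikov variables $Q^\beta$ are indexed by numerical classes of curves. At $Q=\tau=0$ it is the Chen--Ruan product.

Over an algebraic closure of $\Frac\CC[[Q,\tau]]$, this algebra is a product of local algebras $A_1,\dots,A_r$, which we call its \emph{local factors}. They are the joint generalized eigenspaces of the operators $\phi_a\star$. Their dimensions do not change under an injective base change of domains.

\begin{definition}
For a positive integer $m$, put $\langle m\rangle=\prod_px_p^{v_p(m)}\in R$. Define
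\[
\nu(\cX)=\sum_{i=1}^r\langle\dim A_i\rangle\in R.
\]
\end{definition}

\begin{remark}\label{rem:q}
Let $\omega$ be a sufficiently divisible ample class. To compute $\nu$ we may substitute $Q^\beta=q^{\omega\cdot\beta}$, and from now on we usually do so. Indeed, by the divisor equation, $Q$ and the divisor coordinates of $\tau$ enter only through the expressions $Q^\beta e^{\tau\cdot\beta}$. The exponentials are linearly independent, so the substitution is injective on a subring containing the structure constants. The same holds for twisted theories.
\end{remark}

The next lemma lets us restrict $\tau$ to a subspace. It rests on the Lagrangian property of the spectral cover; compare \cite{HMT}.

\begin{lemma}\label{lem:restrict}
Let $N\subset H^{\ev}(\cX)$ be a linear subspace, and let $A$ be a local factor of the algebra obtained by restricting $\tau$ to $N$. Suppose that $A$ is generated by the images of $N$ and of the odd classes. Then $A$ deforms to a single local factor of the same dimension for unrestricted $\tau$. Distinct such $A$ give distinct local factors.
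\end{lemma}

\begin{proof}
Write $\tau=\sum u_i\phi_i+\sum y_j\psi_j$, where the $\phi_i$ form a basis of $N$ and the $\psi_j$ a basis of a complement. Let $k$ be an algebraic closure of $(\Frac\CC[[q,u]])(y)$. The substitution $y\mapsto sy$ embeds $\CC[[q,u,y]]$ in $k[[s]]$. By Hensel's lemma, $A\otimes k$ lifts to a direct factor $\widetilde A$ of the quantum cohomology over $k[[s]]$. By Nakayama's lemma, $\widetilde A$ is generated by the $\phi_i$ and the odd classes. Hence $\psi=\sum y_j\psi_j$ is congruent in $\widetilde A$, modulo nilpotents, to a polynomial $P(\phi_1,\phi_2,\dots)$ with coefficients in $k[[s]]$.

We must show that $\widetilde A$ has only one character with values in the field of Puiseux series over $k$. The derivations $\partial_s$ and $\partial_i=\partial/\partial u_i$ act on this field. Let $\chi$ be a character, and let $\pi$ be the projector onto its generalized eigenspace, of rank $m$. Then $m\chi(\phi)=\tr(\pi\circ\phi\star)$ for even $\phi$. For any derivation $\partial$, the matrix $\partial\pi$ is off-diagonal with respect to $\pi$, so
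\[
m\,\partial\chi(\phi)=\tr\bigl(\pi\circ\partial(\phi\star)\bigr).
\]
The symmetry of four-point functions gives $\partial_s(\phi_i\star)=\partial_i(\psi\star)$. Therefore the values $v_i=\chi(\phi_i)$ satisfy
\[
\partial_sv_i=\partial_i\bigl(P(v)\bigr).
\]
The $v_i$ determine $\chi$. They are integral over $k[[s]]$, and their constant terms are determined by $A$. Suppose that $v\ne v'$ come from two characters, and let $\epsilon>0$ be the least valuation of the $v_i-v_i'$. Then some $\partial_s(v_i-v_i')$ has valuation $\epsilon-1$, whereas $\partial_i(P(v)-P(v'))$ has valuation at least $\epsilon$. This is a contradiction.
\end{proof}

\begin{corollary}\label{cor:product}
We have $\nu(\cX\times\cY)=\nu(\cX)\nu(\cY)$.
\end{corollary}

\begin{proof}
By the product formula \cite{AJT}, the Gromov--Witten classes of $\cX\times\cY$ on $\overline M_{0,n}$ are products of those of $\cX$ and $\cY$. An insertion $\phi\otimes1$ is the unit for the second factor. So the projection formula shows that the quantum product at $\tau'\otimes1+1\otimes\tau''$ is the tensor product of the products at $\tau'$ and $\tau''$. Its local factors are the tensor products of the local factors of $\cX$ and $\cY$. Lemma \ref{lem:restrict} applies to each of them, with $N=H^{\ev}(\cX)\otimes1+1\otimes H^{\ev}(\cY)$.
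\end{proof}

\begin{corollary}\label{cor:nef}
Suppose that $K_\cX$ is nef. Let $e\in H(\cX)$ be a nonzero idempotent of degree zero for the Chen--Ruan product, and suppose that the even classes of degree less than $1$ in $eH(\cX)$ are the multiples of $e$. Then the monomial $\langle\dim eH(\cX)\rangle$ occurs in $\nu(\cX)$.
\end{corollary}

\begin{proof}
Let $N$ be spanned by the even classes of positive degree in $eH(\cX)$. They have degree at least $1$. An invariant of class $\beta$ with additional insertions $\gamma_j$ contributes to $\phi\star\psi$ in degree
\[
\deg\phi+\deg\psi+K_\cX\cdot\beta+\sum_j(\deg\gamma_j-1).
\]
For $\tau\in N$ this is at least $\deg\phi+\deg\psi$, so all classes of positive degree are nilpotent. Lift $e$ to an idempotent $\tilde e$ for the quantum product restricted to $N$. By Nakayama's lemma, the corresponding factor has a basis consisting of $\tilde e$ and of the elements $\tilde e\star\phi$, where $\phi$ runs through a basis of the positive degree part of $eH(\cX)$. This factor is therefore local and satisfies the hypothesis of Lemma \ref{lem:restrict}.
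\end{proof}

\subsection{Torus actions}

Let $T=\CC^*$. By a \emph{$T$-stack} we mean a smooth projective stack $\cW$ with a $T$-action that is trivial on the zero locus of its generating vector field. The connected components $F$ of this locus are the \emph{fixed components}. Let $c_F$ be the sum of the weights of $T$ on the normal bundle $N_F$.

\begin{proposition}\label{prop:torus}
For every $T$-stack $\cW$ we have $\sum_Fc_F\,\nu(F)=0$.
\end{proposition}

\begin{proof}
The equivariant cohomology $H_T=H_T^*(I\cW)$ is free over $H^*_T(\mathrm{pt})=\CC[\lambda]$. Over $\CC(\lambda)$, restriction identifies it with $\bigoplus_FH(F)\otimes\CC(\lambda)$. Fix a homogeneous basis of $H_T$, denote its even members by $\phi_a$, and put
\[
B=\CC[\lambda][[q,\tau]]\subset B'=\CC(\lambda)[[q,\tau]].
\]
Both rings are normal domains. The equivariant quantum product is defined over $B$, because $\cW$ is proper. Let $M$ be its fundamental solution:
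\[
(M\alpha,\alpha')=(\alpha,\alpha')+\sum_{\beta,n}\frac{q^{\omega\cdot\beta}}{n!}\Bigl\langle\alpha,\tau,\dots,\tau,\frac{\alpha'}{z-\psi}\Bigr\rangle_{0,n+2,\beta}.
\]
It satisfies $z\partial_aM=M\circ(\phi_a\star)$. We regard $M$ as a matrix from our basis to a basis of $\bigoplus_FH(F)$. Its coefficients are rational in $\lambda$ and $z$, and we expand them at $z=0$. The first three steps below use standard techniques of equivariant Gromov--Witten theory, as in \cite{Br,CCIT,Ir1,Ir2}.

\medskip
\emph{Step 1. The local factors of $H_T$ are those of the fixed components, twisted by the inverse equivariant Euler classes of their normal bundles.}

Apply virtual localization \cite{GP} to $J=zM1$, restricted to $F$. Consider the fixed stable maps on which the distinguished marked point is the end of a moving component. There $\psi$ has nonzero weight. So their contributions, together with $\tau|_F$, add up to a series $\mathbf t_F(z)$ that is regular at $z=0$. On every other fixed map, the distinguished point lies on a stable map to $F$. The other marked points of that stable map, and the branches attached to it, contribute insertions of $\mathbf t_F(-\psi)$. Thus $J|_F$ lies on Givental's cone for the twisted theory of $F$, up to the usual sign change of $z$. No description of the one-dimensional orbits is needed for this.

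The same computation with one more insertion shows that $M\alpha|_F$ is tangent to the cone at $J|_F$, for every $\alpha\in H_T$. The tangent spaces of the cone are spanned, over power series in $z$, by the columns of the twisted fundamental solution $M_F$ \cite{Gi}. Hence
\begin{equation}\label{eq:factor}
M=\Bigl(\bigoplus_FM_F(\tau_F)\Bigr)\circ U.
\end{equation}
Here $\tau_F=\tau|_F+O(q)$ has coefficients in $B'$, and $U$ is a matrix over $\CC(\lambda)[[z,q,\tau]]$. At $q=\tau=0$ the matrix $U$ is the restriction map, so $U$ is invertible.

Differentiate \eqref{eq:factor}, cancel the $M_F$, and set $z=0$. We find that $U_0=U|_{z=0}$ conjugates $\phi_a\star$ into $\bigoplus_F(\partial_a\tau_F)\star$. Since $\tau\mapsto(\tau_F)_F$ is an invertible change of variables in $B'$, the claim follows.

\medskip
\emph{Step 2. The twist does not change the dimensions of the local factors.}

On a moduli space of stable maps to $F$, the twisting class is $\prod_w(w\lambda)^{-r_w}$ times a multiplicative class congruent to $1$ modulo $\lambda^{-1}$. Here $r_w$ is the rank of the index bundle of the weight $w$ part of $N_F$. By Riemann--Roch, the first factor only rescales the Novikov variables, the sectors of $H(F)$ and the pairing.

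The second factor is covered by the orbifold quantum Riemann--Roch theorem \cite{Ts}. It transforms the cone by a constant loop group element congruent to $1$ modulo $\lambda^{-1}$. Comparing tangent spaces as in Step 1, we see that the two families of quantum multiplications are conjugate after a substitution $\tau\mapsto\tau+O(\lambda^{-1})$. This substitution is an automorphism of $\CC[[\lambda^{-1},Q,\tau]]$. The claim now follows from Remark \ref{rem:q}.

\medskip
\emph{Step 3. There is a matrix $\Sigma$ over $B$, commuting with all the $\phi_a\star$, such that}
\begin{equation}\label{eq:seidel}
U_0\Sigma U_0^{-1}=\bigoplus_Fq^{d_F}\Sigma_F.
\end{equation}
\emph{Here $\Sigma_F$ is a matrix over $B'$ whose eigenvalues at $q=\tau=0$ lie in $\CC^*\lambda^{-c_F}$.}

Let $\cE=(\cW\times(\CC^2\setminus0))/T\to\PP^1$ be the Seidel space. We choose the sign of the action so that a normal direction of weight $w$ has degree $w$ on the sections given by fixed points. We take $\omega$ to be the restriction of an ample class on $\cE$. The group $T\times\CC^*$ acts on $\cE$, and its second factor rotates $\PP^1$ with equivariant parameter $z$.

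The genus zero invariants of section classes, with two marked points over $0$ and $\infty$, define the shift operator. In our basis it is a matrix $\mathbb S$ over $\CC[\lambda,z][[q,\tau]]$, because $\cE$ is proper. It satisfies
\begin{equation}\label{eq:shift}
M\circ\mathbb S=\Bigl(\bigoplus_Fq^{d_F}\gamma_F\Bigr)\circ M|_{\lambda\mapsto\lambda-z},
\qquad
\gamma_F|_{z=0}\doteq\prod_{(\rho,w)}(\rho+w\lambda)^{-w}.
\end{equation}
Here $d_F$ is the degree of the sections given by points of $F$, and $\gamma_F$ is a class on $IF$ that is independent of $q$ and $\tau$. The product runs over the Chern roots $\rho$ of $N_F$ with their weights $w$. The sign $\doteq$ allows a nonzero constant on each component of $IF$.

For varieties, \eqref{eq:shift} is \cite[Theorem 3.14]{Ir1}. The proof is by localization, and for stacks it changes in one place. A fixed stable map consists of one horizontal component and of stable maps to the fibers over $0$ and $\infty$. The latter sum to the two copies of $M$, as for varieties. The horizontal component is a constant section of $F\times\PP^1$. It may now have stacky points at $0$ and $\infty$ with mutually inverse monodromies, so such sections are parametrized by $IF$. A root $(\rho,w)$ gives a line bundle of degree $w$ on the section. If the monodromy acts trivially on it, its Euler characteristic is $w+1$, and one factor is absorbed by the pairing. Otherwise its Euler characteristic is $w$. In both cases the weights on its cohomology are congruent to $\rho+w\lambda$ modulo $z$. The nontrivial eigenspaces of the monodromy on $T_F$ have no cohomology. This gives \eqref{eq:shift}.

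Put $\Sigma=\mathbb S|_{z=0}$. Differentiating \eqref{eq:shift} gives
\[
z\partial_a\mathbb S+(\phi_a\star)\circ\mathbb S=\mathbb S\circ(\phi_a\star)|_{\lambda\mapsto\lambda-z},
\]
so $\Sigma$ commutes with $\phi_a\star$. By \eqref{eq:factor} and \eqref{eq:shift},
\[
U\circ\mathbb S\circ U^{-1}|_{\lambda\mapsto\lambda-z}=\bigoplus_Fq^{d_F}M_F(\tau_F)^{-1}\circ\gamma_F\circ M_F(\tau_F)|_{\lambda\mapsto\lambda-z}.
\]
The left side is regular at $z=0$. On the right, $q^{d_F}$ multiplies a series in $q,\tau$ with constant term $\gamma_F$. Setting $z=0$ proves \eqref{eq:seidel}.

\medskip
\emph{Step 4. Determinants.}

Fix $m\ge1$, and let $n_F$ be the number of local factors of dimension $m$ for $F$. Let $V$ be the sum of the local factors of dimension $m$ of $H_T$. By Galois descent, $V$ is defined over $\Frac B$. It is preserved by $\Sigma$. The element $\delta=\det(\Sigma|_V)$ is a product of eigenvalues of $\Sigma$, so it is integral over $B$. Hence $\delta\in B$.

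By Steps 1 and 2, we have $U_0V=\bigoplus_FV_F$, where $V_F$ is defined over $\Frac B'$ and has dimension $mn_F$. By Step 3 and the normality of $B'$, the determinant of $\Sigma_F$ on $V_F$ lies in $B'$, and its constant term lies in $\CC^*\lambda^{-mn_Fc_F}$. So the coefficient of $q^{m\sum n_Fd_F}\tau^0$ in $\delta$ is a nonzero multiple of $\lambda^{-m\sum n_Fc_F}$. This coefficient is a polynomial in $\lambda$, and therefore $\sum n_Fc_F\le0$. The inverse action of $T$ gives the opposite inequality.
\end{proof}

\subsection{The ring $\cB$}

Let $\cB$ be the $\QQ$-vector space generated by the classes of smooth projective stacks, modulo additivity on disjoint unions and the relations
\begin{equation}\label{eq:relation}
\sum_Fc_F[F]=0
\end{equation}
for all $T$-stacks. The product of stacks makes $\cB$ a ring. By Corollary \ref{cor:product} and Proposition \ref{prop:torus}, $\nu$ defines a ring homomorphism $\cB\to R$.

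Let $K_0(\DM)$ be the Grothendieck ring of stacks, defined by the scissor relations alone. A \emph{stacky blow-up} is a blow-up in a smooth center, followed by a root construction along the exceptional divisor.

\begin{theorem}[Bergh \cite{Bergh}]\label{thm:bergh}
The group $K_0(\DM)$ is presented by the classes of smooth projective stacks, with the relations $[\varnothing]=0$ and $[\widetilde\cX]-[\cE]=[\cX]-[\cZ]$ for the stacky blow-ups $\widetilde\cX\to\cX$ with center $\cZ$ and exceptional divisor $\cE$.
\end{theorem}

This is stated for proper stacks in \cite[Theorem 1.1]{Bergh}, and the same proof gives the projective version. Indeed, every stack is stratified by smooth quasi-projective ones \cite[Proposition 2.1]{Bergh}, and weak factorization preserves projectivity \cite[Theorem 1.2(e)]{Bergh}.

\begin{proposition}\label{prop:B}
There is a ring homomorphism $K_0(\DM)\to\cB$ sending each smooth projective stack to its class. In $\cB$ we have:
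\begin{itemize}
\item[(a)] $[\PP(V)]=r[\cX]$ for a vector bundle $V$ of rank $r$ on any stack $\cX$. In particular $\LL=1$, and every $\CC^*$-torsor has class zero.
\item[(b)] The gerbe of $r$-th roots of a line bundle $L$ on a smooth projective stack $\cX$ has class $r[\cX]$. In particular $[B\mu_r]=r$.
\end{itemize}
\end{proposition}

\begin{proof}
Let $\cX$ be smooth projective. We apply \eqref{eq:relation} four times. When a root stack occurs, we replace $T$ by its $r$-fold cover, but we record the weights of the original $T$.

In $\PP(V\oplus\cO)$, with $T$ scaling $V$, the fixed components are $\cX$ and $\PP(V)$, with $c_F=r$ and $-1$. This gives (a) for smooth projective $\cX$. In the $r$-th root stack of $\PP(L\oplus\cO)$ along its zero section, they are the root gerbe and $\cX$, with $c_F=1/r$ and $-1$. This gives (b).

Let $\cZ\subset\cX$ be smooth of codimension $c$, and let $\cW=\Bl_{\cZ\times0}(\cX\times\PP^1)$. Its fixed components are $\Bl_\cZ\cX$, $\cX$ and $\cZ$, with $c_F=1$, $-1$ and $1-c$. Hence
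\[
[\Bl_\cZ\cX]=[\cX]+(c-1)[\cZ].
\]
For $c=1$, take the $r$-th root stack of $\cW$ along its exceptional divisor. Its fixed components are the root stack $\sqrt[r]{(\cX,\cZ)}$, $\cX$ and $\cZ\times B\mu_r$, with $c_F=1$, $-1$ and $1/r-1$. Hence
\[
[\sqrt[r]{(\cX,\cZ)}]=[\cX]+(r-1)[\cZ].
\]
These four formulas imply the relations of Theorem \ref{thm:bergh}.

For general $\cX$, we prove (a) by induction on the dimension. A dense open substack of $\cX_{\mathrm{red}}$ has a smooth projective compactification. After blowing up the boundary, we may assume that $V$ extends to it as a vector bundle. The formula holds for the compactification, and the strata added and removed have smaller dimension.
\end{proof}

The measure in Theorem \ref{thm:main} is the composite $K_0(\cV)\to K_0(\DM)\to\cB\to R$, which we also denote by $\nu$.

\section{Symmetric powers of stacks}\label{sec:sym}

For a stack $\cX$, put
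\[
\sigma_t(\cX)=\sum_{n\ge0}[\cX^n/S_n]\,t^n,
\]
where the coefficients are the classes of the quotient \emph{stacks}. The usual stratification shows that $\sigma_t$ is a homomorphism from $K_0(\DM)$ to the multiplicative group $1+tK_0(\DM)[[t]]$. In this section we compare $\sigma_t(X)$ with $Z(X,t)$.

\begin{lemma}\label{lem:descent}
The map $\sigma_t$ induces a homomorphism $\cB\to1+t\cB[[t]]$.
\end{lemma}

\begin{proof}
The target is uniquely divisible, so it is enough to check the relations \eqref{eq:relation}. If $\cW$ is a $T$-stack, then so is $[\cW^n/S_n]$. Its fixed components are the products $\prod_F[F^{n_F}/S_{n_F}]$ with $\sum n_F=n$, and their weight sums are $\sum n_Fc_F$. The resulting relations, for all $n$, say that
\[
\sum_Fc_F\,t\frac{d}{dt}\log\sigma_t(F)=0.
\]
Hence $\prod_F\sigma_t(F)^{c_F}=1$.
\end{proof}

Let $\mathbb G$ be the Grothendieck ring of finite groupoids under disjoint union. It is freely spanned by the stacks $BG$ with $G$ finite, and $\sigma_t$ is defined on it. There are unique elements $a_k\in\mathbb G$, with $a_1=1$, such that
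\begin{equation}\label{eq:ak}
\frac1{1-t}=\prod_{k\ge1}\sigma_{t^k}(a_k).
\end{equation}

\begin{lemma}\label{lem:power}
For a quasi-projective variety $X$, we have $Z(X,t)=\prod_k\sigma_{t^k}(a_k[X])$ over $K_0(\DM)$. If $T$ acts on $X$, this identity holds $T$-equivariantly.
\end{lemma}

\begin{proof}
We use the power structure of \cite{GLM}, with groupoids as labels. Let $f=1+\sum A_kt^k$, where the $A_k$ are finite groupoids. Let $f^X$ be the generating series of the stacks of finite subsets of $X$ in which each point is labelled by an object of some $A_k$. Such a point has weight $t^k$.

A pair of labelled subsets is the same as one subset labelled by pairs, so $(fg)^X=f^Xg^X$. Every element of $1+t\mathbb G[[t]]$ is a quotient of two series with effective coefficients. Thus $f\mapsto f^X$ extends to a homomorphism on this group. It is $t$-adically continuous and commutes with $t\mapsto t^k$. Stratifying by the support in $X$ gives
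\[
\Bigl(\frac1{1-t}\Bigr)^X=Z(X,t),\qquad\sigma_t(A)^X=\sigma_t(A\times X).
\]
Now raise \eqref{eq:ak} to the power $X$. All the stratifications used are natural in $X$, which gives the equivariant statement.
\end{proof}

\begin{proposition}\label{prop:compare}
The images of the $a_k$ in $\cB$ are rational numbers. Consequently, for every quasi-projective variety $X$,
\[
Z(X,t)=\prod_{k\ge1}\sigma_{t^k}(X)^{a_k}\quad\text{in }\cB[[t]],
\]
and the coefficients of $Z(X,t)$ and of $\sigma_t(X)$ generate the same $\QQ$-subalgebra of $\cB$.
\end{proposition}

\begin{proof}
Consider stacks $\cU=[Y/G]$, where $G$ is finite and $G\times T$ acts on the variety $Y$. Let $\cU^T=[Y^T/G]$, and let $\cU^\circ$ be its complement. The quotient $[\cU^\circ/T]$ is a Deligne--Mumford stack. Put
\[
\theta(\cU)=[\cU^T]+\varepsilon[\cU^\circ/T]\in\cB[\varepsilon]/(\varepsilon^2).
\]
This is additive over invariant stratifications. It is also multiplicative, since $[(\cU_1^\circ\times\cU_2^\circ)/T]$ is a $\CC^*$-torsor over $[\cU_1^\circ/T]\times[\cU_2^\circ/T]$ and so has class zero.

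Apply $\theta$ to Lemma \ref{lem:power} for $X=\Aff^1$ with the scaling action. The variety $\Sym^n\Aff^1$ is a product of lines of weights $1,\dots,n$. So $\theta(\Sym^n\Aff^1)=\prod_{j\le n}(1+j\varepsilon)$ by Proposition \ref{prop:B}(b). For a finite groupoid $A$, the stack $[(A\times\Aff^1)^n/S_n]$ is a vector bundle of rank $n$ and weight one over $[A^n/S_n]$. By Proposition \ref{prop:B}(a), its image under $\theta$ is $(1+\varepsilon)^n[A^n/S_n]$. We obtain
\begin{equation}\label{eq:epsilon}
\prod_{k\ge1}\sigma_{(1+\varepsilon)t^k}(a_k)=\sum_{n\ge0}\Bigl(1+\binom{n+1}2\varepsilon\Bigr)t^n.
\end{equation}

Let $b_n=[BS_n]\in\cB$, so that $\sigma_t(1)=\sum b_nt^n$. We have $a_1=b_1=1$. Let $n\ge2$, and suppose that $a_k,b_k\in\QQ$ for all $k<n$. For these $k$, Lemma \ref{lem:descent} gives $\sigma_t(a_k)=\sigma_t(1)^{a_k}$. The coefficient of $t^n$ in \eqref{eq:epsilon} then shows that
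\[
(1+n\varepsilon)b_n+(1+\varepsilon)a_n\in\QQ+\QQ\varepsilon.
\]
Hence $a_n,b_n\in\QQ$. The product formula now follows from Lemmas \ref{lem:descent} and \ref{lem:power}. Since $a_1=1$, it can be solved recursively for the coefficients of $\sigma_t(X)$.
\end{proof}

\begin{remark}
Solving \eqref{eq:epsilon}, one finds that $a_k$ is the M\"obius function, so $\sigma_t(X)=\prod_kZ(X,t^k)$. The same formula for derived categories was conjectured by Galkin and Shinder \cite{GS} and proved in \cite{BGLL}. We will not need the values of the $a_k$.
\end{remark}

\section{Irrationality theorem}\label{sec:main}

\subsection{The gerbe of a conic bundle}

Let $X\to S$ be a standard conic bundle with discriminant $\Delta$. It is defined by a quadratic form on a vector bundle $E$ of rank three, with values in a line bundle $L$. \'Etale locally, this form is
\[
y_0^2+y_1^2+y_2^2,\qquad y_0^2+uy_1^2+y_2^2,\qquad\text{or}\qquad y_0^2+uy_1^2+vy_2^2,
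\]
where $u,v$ are local coordinates on $S$ \cite[Chapitre I]{Be}. The components of the singular fibers define a double cover of $\Delta$. Since $X\to S$ is standard, this cover is irreducible over each irreducible component of $\Delta$.

We remove the singular fibers by passing to a root stack, as in \cite{HKT}. Let $\cS\to S$ be obtained by extracting a square root of each local branch of $\Delta$ \cite{MO}, and let $\cD\subset\cS$ be the reduced preimage of $\Delta$. The form embeds $E$ in $E^\vee\otimes L$. On $\cS$, let $E'$ be the reflexive hull of $E+(E^\vee\otimes L)(-\cD)$. In the third chart above, $E'$ has the basis $e_0$, $e_1/\sqrt u$, $e_2/\sqrt v$, and the other charts are similar. So the form is nondegenerate on $E'$. It defines a smooth conic bundle $\cP\to\cS$ that agrees with $X$ over $S\setminus\Delta$. The stabilizers of $\cS$ act faithfully on the fibers of $\cP$.

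Let $\cG\to\cS$ be the $\mu_2$-gerbe of liftings to $\mathrm{SL}_2$ of the $\mathrm{PGL}_2$-torsor associated with $\cP$. It is a smooth projective stack of dimension two with coarse space $S$. Its canonical class is the pullback of $K_S+\Delta/2$.

Let $\cC\subset\cB$ be the $\QQ$-span of the classes of smooth projective curves. Since $\LL=1$, it contains the classes of all varieties of dimension at most one and of all birationally ruled surfaces.

\begin{lemma}\label{lem:class}
If $X'$ is a smooth projective threefold birational to $X$, then $[X']-[\cG]\in\cC$.
\end{lemma}

\begin{proof}
By weak factorization \cite{AKMW}, we have $[X']-[X]\in\cC$.

The stack $\cP\times_\cS\cG$ is the projectivization of a rank two bundle on $\cG$ with trivial determinant. Its line bundle $\cO(-1)$ identifies it with the gerbe of square roots of $\omega_{\cP/\cS}$ over $\cP$. Proposition \ref{prop:B} gives $2[\cG]=2[\cP]$.

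It remains to show that the parts of $X$ and $\cP$ over $\Delta$ have classes in $\cC$. Away from points with nontrivial stabilizer, both are varieties whose two-dimensional components are fibered in rational curves. The stabilizers of $\cP$ are cyclic subgroups of $\mu_2^2$, and they are nontrivial on a locus of dimension at most one. This locus is stratified by $\mu_2$-gerbes over points and smooth affine curves. Such gerbes are trivial, and $[B\mu_2]=2$.
\end{proof}

Multiplication by $-1\in\mu_2$ is an involution $\iota$ of the inertia stack $I\cG$, and it preserves ages. Let $H^-\subset H(\cG)$ be the eigenspace on which $\iota$ acts by $-1$. Let $a$ and $b$ be the dimensions of its even and odd parts.

\begin{lemma}\label{lem:gap}
The degree zero part of $H^-$ is one-dimensional. All other homogeneous even classes in $H^-$ have degree at least $1$, and all odd classes have degree at least $1/2$.
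\end{lemma}

\begin{proof}
The ages on $I\cG$ are $0$, $1/2$ and $1$. The age zero part consists of two copies of $\cG$, exchanged by $\iota$. It contributes a copy of $H^*(S)$ to $H^-$. The only other even classes of degree less than $1$ are combinations of the fundamental classes of the components of age $1/2$. So it is enough to show that $\iota$ preserves each of these components.

Each of them dominates a component of $\Delta$. Over a general point of $\Delta$, the stabilizer of $\cG$ is $\mu_4\subset\mathrm{SL}_2$. Its elements of age $1/2$ are the two of order four, and $\iota$ exchanges them. Such an element is determined by its eigenline with eigenvalue $\sqrt{-1}$, that is, by one of the two fixed points on the fiber of $\cP$. In the second chart these points are given by $y_0^2+y_2^2=0$, so they correspond to the two components of the fiber of $X$. The resulting double cover is irreducible over each component of $\Delta$.
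\end{proof}

Define positive integers $d_n$ by
\begin{equation}\label{eq:dn}
\sum_{n\ge0}d_nt^n=\prod_{k\ge1}\frac{(1+t^k)^b}{(1-t^k)^a}.
\end{equation}

\begin{proposition}\label{prop:factor}
If $2K_S+\Delta$ is nef, then the monomial $\langle d_n\rangle$ occurs in $\nu([\cG^n/S_n])$ for every $n$.
\end{proposition}

\begin{proof}
The canonical class of $\cY=[\cG^n/S_n]$ is nef. The fixed stack of a permutation acting on $\cG^n$ is a product of copies of $I\cG$, one for each cycle. As in \cite{WZ}, it follows that
\[
H(\cY)=\bigoplus_{\sum km_k=n}\ \bigotimes_k\Sym^{m_k}H(\cG),
\]
with symmetric powers taken in the super sense. Since $\dim\cG=2$, each cycle of length $k$ raises the degree by $k-1$.

The degree zero part of $H(\cY)$ is $\CC[\mu_2^n]^{S_n}$. Let $\epsilon_i$ generate the $i$-th copy of $\mu_2$, and put $e=\prod_i(1-\epsilon_i)/2$. The $\epsilon_i$ act trivially on tangent spaces, so Chen--Ruan multiplication by them involves no obstruction bundle. Thus $\epsilon_i$ acts by $\iota$ on the copy of $I\cG$ attached to the cycle containing $i$. Therefore
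\[
eH(\cY)=\bigoplus_{\sum km_k=n}\ \bigotimes_k\Sym^{m_k}H^-,
\]
and this space has dimension $d_n$.

Consider an even monomial in this space that is not a multiple of $e$. It involves a cycle of length at least two, or an even class of positive degree, or two odd classes. In each case it has degree at least $1$, by Lemma \ref{lem:gap}. So Corollary \ref{cor:nef} applies.
\end{proof}

\subsection{Two lemmas on power series}

The first lemma adapts an argument of Schinzel and Wirsing \cite{SW} for the partition function.

\begin{lemma}\label{lem:primes}
Let $a\ge1$ and $b\ge0$ be integers. Infinitely many primes divide at least one of the numbers $d_n$ in \eqref{eq:dn}.
\end{lemma}

\begin{proof}
Up to a power of $t$, the series \eqref{eq:dn} is a quotient of powers of Dedekind eta functions, with dominant singularity at $t=1$. The circle method \cite{HR,Wr} gives a complete asymptotic expansion
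\[
d_n\sim n^\gamma e^{c\sqrt n}\bigl(c_0+c_1n^{-1/2}+c_2n^{-1}+\cdots\bigr),\qquad c=\pi\sqrt{(2a+b)/3},\quad c_0>0.
\]
Suppose that all the $d_n$ are products of $r\ge1$ fixed primes. Write $\log d_n=g(n)+O(n^{-2r})$, where $g(x)=c\sqrt x+\gamma\log x+\sum_{i\ge0}c_i'x^{-i/2}$ is a finite sum. Then $|g^{(m)}(x)|\asymp x^{1/2-m}$ for each $m\ge0$.

The exponents in the factorizations of $d_n,\dots,d_{n+2r-1}$ are $O(\sqrt n)$. Apply Siegel's lemma to $r$ equations in $2r$ unknowns. It gives integers $h_j=O(\sqrt n)$, not all zero, such that
\[
\sum_{j=0}^{2r-1}h_j\log d_{n+j}=0.
\]
Let $m\ge0$ be the least integer such that $h=\sum_jh_jj^m\ne0$. The Vandermonde determinant shows that $m<2r$. Taylor's formula now gives
\[
0=\frac h{m!}\,g^{(m)}(n)+O(n^{-m}).
\]
Since $|h|\ge1$, this is impossible for large $n$.
\end{proof}

We say that a series in $R[[t]]$ is \emph{of finite type} if only finitely many of the variables $x_p$ occur in it.

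\begin{lemma}\label{lem:ade}
If $f\in R[[t]]$ satisfies a nontrivial algebraic differential equation over $\Frac(R)(t)$, then $f$ is of finite type.
\end{lemma}

\begin{proof}
Choose a nonzero polynomial $P(t,y_0,\dots,y_r)$ over $R$ with $P(t,f,\dots,f^{(r)})=0$, of least degree in the $y_i$. By minimality, the derivatives $\partial P/\partial y_i$ do not all vanish at $f$. If $x_p$ does not occur in $P$, then $g_p=\partial f/\partial x_p$ solves the nonzero linear equation
\[
\sum_i\frac{\partial P}{\partial y_i}(t,f,\dots,f^{(r)})\,g^{(i)}=0.
\]
Its solutions form a finite-dimensional space over $\Frac R$. So the nonzero solutions have bounded order of vanishing at $t=0$. Each coefficient of $f$ involves finitely many variables, and therefore $g_p=0$ for almost all $p$.
\end{proof}

\subsection{Proofs of the main theorems}

\begin{proposition}\label{prop:transcendence}
Suppose that $2K_S+\Delta$ is nef. Let $Y$ be a quasi-projective variety with $[Y]-[\cG]\in\cC$. Then $Z_\nu(Y,t)$ satisfies no nontrivial algebraic differential equation.
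\end{proposition}

\begin{proof}
By Lemma \ref{lem:descent}, the classes $\alpha\in\cB$ for which $\nu(\sigma_t(\alpha))$ is of finite type form a $\QQ$-subspace $\cB_0$. By Proposition \ref{prop:compare}, the class of a quasi-projective variety lies in $\cB_0$ if and only if its series $Z_\nu$ is of finite type. Kapranov's theorem therefore gives $\cC\subset\cB_0$. Proposition \ref{prop:factor} and Lemma \ref{lem:primes} give $[\cG]\notin\cB_0$. Hence $[Y]\notin\cB_0$, and Lemma \ref{lem:ade} applies.
\end{proof}

We also need the minimal model program for conic bundles and the classical rationality constructions.

\begin{theorem}[see \cite{Is,CI,Pr}]\label{thm:mmp}
Let $X\to S$ be a standard conic bundle, and let $S\to S'$ be the result of a $(K_S+\Delta/2)$-minimal model program. Then $S'$ is smooth, and $X$ is birational to a standard conic bundle over $S'$ whose discriminant $\Delta'$ is the pushforward of $\Delta$. If $2K_S+\Delta$ is pseudo-effective, then $2K_{S'}+\Delta'$ is nef. Otherwise one of the following holds:
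\begin{itemize}
\item[(i)] $S'$ is a $\PP^1$-bundle over a curve $C$, and $\Delta'$ has degree at most $3$ on its fibers. In this case $X$ is birational to $C\times\PP^2$.
\item[(ii)] $S'=\PP^2$ and $\deg\Delta'\le5$. In this case $X$ is rational or birational to a smooth cubic threefold.
\end{itemize}
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Theorem \ref{thm:mmp}, we may choose the standard conic bundle so that $2K_S+\Delta$ is nef. Now apply Lemma \ref{lem:class} and Proposition \ref{prop:transcendence}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:criterion}]
Clearly (a) implies (b) and (c). Since $\nu(\LL)=1$, each of (b) and (c) makes $Z_\nu(X,t)$ a rational function over $\Frac R$. So each implies (d), by Theorem \ref{thm:main}. Theorem \ref{thm:mmp} shows that (d) implies (e).

Assume (e). By weak factorization, $[X]$ is a $\ZZ[\LL]$-linear combination of classes of points and smooth projective curves. The zeta function turns sums into products, and $Z(Y\times\Aff^1,t)=Z(Y,\LL t)$ by \cite[Lemma 4.4]{Go}. So (a) follows from Kapranov's theorem.
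\end{proof}

\section{Some applications}\label{sec:applications}

Combining Theorem \ref{thm:criterion} with \cite{Sh} extends Theorem \ref{thm:LL} to the following threefolds.

\begin{proposition}
Let $X$ be a smooth connected projective threefold that is not birational to a smooth cubic. Suppose that $X$ is not uniruled, or is birational to a conic bundle, or is birational to a del Pezzo fibration of degree at least $4$. Then $Z(X,t)$ is rational if and only if $X$ is birational to $C\times\PP^2$ for some curve $C$.
\end{proposition}

\begin{proof}
A threefold that is not uniruled has nonnegative Kodaira dimension, by the theorems of Mori and Miyaoka. Its zeta function is irrational by \cite[Theorem 1.2]{Sh}.

A del Pezzo surface over the function field of a complex curve has a dense set of rational points. If its degree is at least $5$, it is rational. If its degree is $4$, its blow-up at a general point is a cubic surface containing a line, and hence a conic bundle. So the remaining cases fall under Theorem \ref{thm:criterion}.
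\end{proof}

Rationality of the zeta function is a birational invariant of smooth projective threefolds. It is not a stable birational invariant of them.

\begin{proposition}\label{prop:stable}
There is a stably rational smooth projective threefold $X$ whose zeta function is irrational over $K_0(\cV)$ and over $K_0(\cV)[1/\LL]$. Its image is rational both in $K_0(\cV)/(\LL)$ and in the Grothendieck ring of Chow motives with rational coefficients.
\end{proposition}

\begin{proof}
Let $f(s)$ and $g(s)$ be general polynomials of degrees $6$ and $9$. Let $X\to S$ be a standard model of the conic bundle
\[
y^2-\bigl(4f(s)^3+27g(s)^2\bigr)z^2=x^3+f(s)x+g(s)
\]
over the $(x,s)$-plane. By \cite{BCSS}, $X$ is stably rational but not rational. This excludes case (i) of Theorem \ref{thm:mmp}. The discriminant contains the curve $x^3+f(s)x+g(s)=0$, which has genus $7$. This excludes case (ii). Hence $2K_S+\Delta$ is pseudo-effective, and Theorem \ref{thm:main} applies.

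On the other hand, $[X]\equiv1$ modulo $\LL$ by \cite{LL1}, so $Z(X,t)\equiv1/(1-t)$. The motive of $X$ is a sum of Tate motives and a twist of $h^1$ of an abelian variety \cite{GG}. Its zeta function is therefore rational.
\end{proof}

The method also applies in higher dimension.

\begin{proposition}
Let $Y\subset\PP^{2k}$ be any smooth complete intersection of three quadrics, with $k\ge3$. Then $Z_\nu(Y,t)$ satisfies no nontrivial algebraic differential equation. In particular, $Z(Y,t)$ is irrational over $K_0(\cV)[1/\LL]$.
\end{proposition}

\begin{proof}
Let $W\to\PP^2$ be the family of quadrics containing $Y$. Projection to $\PP^{2k}$ gives $[W]=[\PP^{2k}][\PP^1]+\LL^2[Y]$. By \cite[Chapitre VI]{Be}, the discriminant $\Delta$ of the family is a nodal curve of degree $2k+1$, and the rulings of the singular quadrics define an admissible double cover of it. Let $X\to\PP^2$ be a standard conic bundle with the same discriminant and double cover \cite[\S3]{Pr}.

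Over $\CC(\PP^2)$, quadratic forms of rank at least $5$ are isotropic. So the generic form of $W$ is the sum of a ternary form and $k-1$ hyperbolic planes. The conic of the ternary form has the same residues as the generic fiber of $X$, and hence is isomorphic to it. Over some dense open $U\subset\PP^2$, we therefore have
\[
[W_U]-\LL^{k-1}[X_U]\in\ZZ[\LL]\cdot[U].
\]
Over the function field of a curve, forms of rank at least $3$ are isotropic. So the parts of $W$ and $X$ over $\PP^2\setminus U$ have classes in $\cC$. Thus $[Y]-[X]\in\cC$. Since $\deg\Delta\ge7$, the class $2K_{\PP^2}+\Delta$ is ample. Lemma \ref{lem:class} and Proposition \ref{prop:transcendence} finish the proof.
\end{proof}

\end{document}
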